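\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GSp}{\mathrm{GSp}}\newcommand{\GU}{\mathrm{GU}}
\newcommand{\Q}{\mathbf{Q}}\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}\newcommand{\F}{\mathbf{F}}
\newcommand{\cO}{\mathcal{O}}\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}\newcommand{\cC}{\mathcal{C}}
\newcommand{\cA}{\mathcal{A}}\newcommand{\fm}{\mathfrak{m}}
\newcommand{\rhobar}{\overline{\rho}}\newcommand{\rbar}{\overline{r}}
\newcommand{\JH}{\mathrm{JH}}\newcommand{\rec}{\mathrm{rec}}
\newcommand{\pair}[1]{\langle #1\rangle}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ind}{Ind}
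\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Conv}{Conv}

\title{The weight part of Serre's conjecture for inner forms of $\GL_n$ and $\GSp_4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We formulate a Serre weight conjecture for inner forms of $\GL_n$ and $\GSp_4$ that are not quasi-split at $p$, and for all their parahoric subgroups. We prove it for $\GL_m(D)$ with $m\ge2$, where $D$ is a division algebra of any degree over an unramified $p$-adic field, and for the quaternionic unitary group $\GU_2(D)$ over $\Q$. The Galois representation is assumed to be tame and sufficiently generic at $p$ and to satisfy Taylor--Wiles conditions. In particular, we determine the weights in which such a representation occurs on the superspecial locus of the Siegel threefold.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

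\section{Introduction}

\subsection{Background}
Serre showed that the Hecke eigensystems of mod $p$ modular forms are those of functions on the quaternion algebra ramified at $p$ and $\infty$ \cite{Ser}. On the quaternionic side a weight is a character of $\F_{p^2}^\times$, and one can ask which weights carry a given Galois representation $\rbar$. The answer follows from work of Khare \cite{Kha}. Gee--Savitt extended it to totally real fields \cite{GS}. Ghitza generalized Serre's correspondence to Siegel modular forms, the quaternion algebra being replaced by the group $\GU_g(D)$ \cite{Ghi}. His theorem does not say which weights occur.

In higher rank, the weight part of Serre's conjecture was formulated by Herzig \cite{Her} and by Gee--Herzig--Savitt \cite{GHS} for groups that are unramified at $p$. They attach an explicit set $W^?(\rhobar)$ of weights to a tame local representation $\rhobar$. For sufficiently generic $\rhobar$, the conjecture was proved by Le--Le Hung--Levin--Morra when the group at $p$ is $\GL_n$ \cite{LLHLM}, and by Lee when it is $\GSp_4$ \cite{Lee} (see also \cite{LLL}). For division algebras, Dotto has studied the related Breuil--M\'ezard conjecture \cite{Dot}. To our knowledge, the modular weights of a group that is not quasi-split at $p$ have been determined only for forms of $\GL_2$. This article determines them for inner forms of arbitrary rank.

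\subsection{The predicted weights}
For this subsection, let $G$ be $\GL_n$ or $\GSp_4$ over $\Q_p$, with character lattice $X$ and Weyl group $W$. For a restricted weight $\xi$, the Deligne--Lusztig representations $R_w(\xi)$ of $G(\F_p)$, $w\in W$, have the common constituent
\[
\kappa(\xi)=F(w_0\xi+(p-1)\eta)
\]
modulo $p$. Let $K$ be a parahoric subgroup of an inner form of $G$. The root system of its reductive quotient is a subsystem of that of $G$, and its maximal tori are indexed by a coset $W_Ku\subset W$. The same construction attaches a Serre weight $\sigma_K(\xi)$ of $K$ to each $K$-restricted $\xi$. For $w\in W_Ku$ and a generic $\xi$, put $\sigma_K(w,\xi)=\sigma_K(\xi^\flat)$, where $\xi^\flat$ is $K$-restricted and congruent to $\xi$ modulo $(p-w)X$.

\begin{defn}[Definition \ref{def:W?}]
The set $W^?_K(\rhobar)$ consists of the weights $\sigma_K(w,\xi)$, where $w\in W_Ku$ and $\xi$ is a $K$-dominant $W$-conjugate of a restricted $\xi_0$ with $\kappa(\xi_0)\in W^?(\rhobar)$.
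\end{defn}

If the inner form is split and $K=G(\Z_p)$, this is $W^?(\rhobar)$.

\subsection{The main result}
We consider two kinds of definite groups $\cG$ (see \S\ref{sub:aut}).
\begin{itemize}
\item[(S)] $\cG=\GU_2(D)$ for a definite quaternion algebra $D$ over $\Q$.
\item[(U)] $\cG$ is a definite unitary group of a division algebra, over a totally real field $F^+$ in which $p$ is unramified, and $\cG(F^+_v)\simeq\GL_{m_v}(D_v)$ with $m_v\ge 2$ for all $v\mid p$.
\end{itemize}
Fix a level $U^p$ away from $p$. Let $W_K(\rbar)$ be the set of irreducible mod $p$ representations of $K$ in which $\rbar$ is modular at this level.

\begin{thm}[Theorem \ref{thm:main}]\label{thmx:main}
Suppose that $\rbar$ is automorphic for $\cG$ of level $U^p$ and satisfies the Taylor--Wiles conditions. Suppose that its restriction $\rhobar$ to the places above $p$ is tame and sufficiently generic. Then
\[
W_K(\rbar)=W^?_K(\rhobar)
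\]
for every parahoric subgroup $K$. In particular, $W_K(\rbar)$ depends only on the restriction of $\rhobar$ to inertia.
\end{thm}

Take $D$ ramified exactly at $p$ and $\infty$ in case (S), and $K=\GU_2(\cO_{D_p})$. By \cite{Ghi}, the automorphic forms in question are the sections of automorphic vector bundles on the superspecial locus of the Siegel threefold. Theorem \ref{thmx:main} therefore gives the weights in Ghitza's correspondence in genus two. The split group always has $20$ predicted weights. The superspecial locus has $44$, $46$, $48$, $54$ or $64$, depending on $\rhobar$ (\S\ref{sub:GU2}).

\begin{rmk}
Genericity is the polynomial condition of \cite{LLHLM,Lee}, and the polynomial is not explicit. The anisotropic case $m_v=1$ is not covered. There our argument proves only the inclusion $W_K(\rbar)\subset W_K^?(\rhobar)$ (Remark \ref{rmk:anisotropic}).
\end{rmk}

\subsection{The method}
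The Galois deformation rings do not depend on the inner form. We use three facts about them from \cite{LLHLM,Lee}: they are domains, the components of their special fibers are labeled by Serre weights of the split group, and they satisfy the Breuil--M\'ezard identities. We also follow \cite{LLHLM} in proving that a weight is modular by finding a component which no other constituent of a type can support.

Two difficulties are specific to inner forms. First, the weights of $K$ do not label the components. We represent types by points of a Euclidean space, so that the types containing a given weight lie in a polytope, and we compare the polytopes for $K$ and for $G$ by convexity.

Second, the argument for split groups starts from the potentially diagonalizable lifts of certain extremal types, and those types need not exist on the inner form. Instead we show that the cycles of all types attached to one torus are linearly independent. A single deformation ring of larger Hodge type then forces their patched modules to have the same rank. Finally, we pass from one torus to another by varying the parahoric subgroup.

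\subsubsection*{Organization of the paper}
Section \ref{sec:types} contains the representation theory and the combinatorics. Section \ref{sec:def} treats deformation rings, and \S\ref{sec:global} constructs the patching functors. The main theorem is proved in \S\ref{sec:app}.

\subsection{Notation}
Let $G$ be $\GL_n$ or $\GSp_4$; in the second case put $n=4$. Let $\cO_p=\prod_{v\mid p}\cO_v$ be a finite \'etale $\Z_p$-algebra. The coefficient ring $\cO$ is the ring of integers of a sufficiently large \emph{unramified} extension of $\Q_p$. Put $\mathcal J=\Hom(\cO_p,\cO)$.

Let $X=X^*(T)^{\mathcal J}$, where $T\subset G$ is the diagonal torus. We write $\Phi$ for the set of roots, $\Lambda$ for the root lattice, $W$ for the Weyl group, $w_0$ for its longest element, and $X^0=X^W$. Frobenius permutes $\mathcal J$ and induces an automorphism $\varphi$ of $X$. Each component of $\eta\in X$ is $(n-1,\dots,0)$ for $\GL_n$, and $(2,1;0)$ for $\GSp_4$ in the coordinates of \cite[\S2.1]{Lee}. For dominant $\lambda$, let $V(\lambda)$ be the algebraic representation of highest weight $\lambda$. Fix a $W$-invariant Euclidean seminorm $|\cdot|$ on $X_\R$ with kernel $X^0_\R$.

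For $w\in W\varphi$, let $T_w$ be the group of points of the corresponding torus over $\F_p$. Its character group is $X/(p-w)X$. A weight $\nu\in X$ gives a character $\theta_{w,\nu}$ of $T_w$, a Deligne--Lusztig representation $R_w(\nu)$ of $G(\cO_p/p)$, and a tame inertial type $\tau(w,\nu)$. For $w=s\varphi$ these are the $R_s(\nu)$ and $\tau(s,\nu)$ of \cite{LLHLM,Lee}.

The cyclotomic character $\epsilon$ has Hodge--Tate weight $1$, and the Artin map sends uniformizers to geometric Frobenius elements.

\section{Types and weights}\label{sec:types}

\subsection{Parahoric subgroups}\label{sub:parahoric}
Let $G'$ be an inner form of $G$ over $\cO_p[1/p]$, viewed as a group over $\Q_p$. Fix an Iwahori subgroup $I\subset G'(\Q_p)$. Over $\Q_p^{\rm ur}$ we identify $G'$ with the split group. Frobenius then permutes the affine simple roots, and the reductive quotient of $I$ is $T_u$ for an element $u\in W\varphi$.

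Every parahoric subgroup is conjugate to one containing $I$. The parahorics $K\supset I$ correspond to the Frobenius-stable sets of affine simple roots that contain no connected component of the affine diagram. The linear parts of these affine roots form a $u$-stable base $\Delta_K$ of a root system $\Phi_K\subset\Phi$. Let $W_K$ be its Weyl group, $w_K$ the longest element, and $X_K^0=X^{W_K}$.

The reductive quotient of $K$ has character lattice $X$, roots $\Phi_K$, and simply connected derived group. Its maximal tori are the $T_w$ with $w\in W_Ku$. Let $R^K_w(\nu)$ be its Deligne--Lusztig representation attached to $(T_w,\theta_{w,\nu})$, inflated to $K$. Then
\[
R^K_u(\nu)=\Ind_I^K\theta_{u,\nu},\qquad R^K_{zwz^{-1}}(z\nu)\simeq R^K_w(\nu)\quad(z\in W_K).
\]

We call $G'$ \emph{isotropic} if none of its factors is compact modulo center.

\begin{lemma}\label{lem:generate}
If $G'$ is isotropic, the groups $W_K$ for $K\supset I$ generate $W$.
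\end{lemma}
\begin{proof}
In each factor Frobenius has at least two orbits on the affine simple roots. Hence each orbit defines a parahoric subgroup, and every simple reflection lies in some $W_K$.
\end{proof}

A \emph{Serre weight} of $K$ is an irreducible smooth $\overline\F_p$-representation of $K$. We write $F_K(\lambda)$ for the one of highest weight $\lambda$; it depends only on $\lambda$ modulo $(p-u)X_K^0$. Choose $\eta_K\in X$ with $\pair{\eta_K,\alpha^\vee}=1$ for $\alpha\in\Delta_K$. Call $\xi\in X$ \emph{$K$-restricted} if $0<\pair{\xi,\alpha^\vee}<p$ for $\alpha\in\Delta_K$. For such $\xi$ put
\[
\sigma_K(\xi)=F_K\bigl(w_K\xi+(p-u)\eta_K\bigr).
\]
In the \emph{split case} $G'=G$, $K=G(\cO_p)$, $u=\varphi$, we write $\kappa(\xi)$ for this weight.

\begin{lemma}\label{lem:tensor}
Let $m_\zeta$ be the multiplicity of the weight $\zeta$ in $V(\lambda)$. In the Grothendieck group of mod $p$ representations of $K$,
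\[
[\overline{R^K_w(\nu)\otimes V(\lambda)}]=\sum_\zeta m_\zeta\,[\overline{R^K_w(\nu+\zeta)}].
\]
\end{lemma}
\begin{proof}
The Brauer character of $\overline{V(\lambda)}$ restricts to $\sum m_\zeta\theta_{w,\zeta}$ on $T_w$. Apply the character formula \cite[Theorem 4.2]{DL} at semisimple elements.
\end{proof}

\subsection{Inertial local Langlands}
Let $\rec$ be the local Langlands correspondence for $G'$. For $\GL_m(D)$ it is defined through the Jacquet--Langlands correspondence. For $\GSp_4$ and $\GU_2(D)$ it is that of \cite{GT,GTan}. A tame type is \emph{regular} if at each place it is a sum of $n$ distinct characters.

\begin{prop}\label{prop:ILLC}
Let $\pi$ be an irreducible smooth representation of $G'(\Q_p)$ in characteristic zero whose restriction to $K$ contains $R_w^K(\nu)$. Suppose that $K=I$ or that $\tau(w,\nu)$ is regular. Then $\rec(\pi)$ has inertial type $\tau(w,\nu)$.
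\end{prop}
\begin{proof}
The torus $T_w$ is elliptic in a Levi subgroup of the reductive quotient of $K$. The representation $R_w^K(\nu)$ is parabolically induced from the cuspidal representation of this Levi subgroup attached to $(T_w,\theta_{w,\nu})$. By \cite{Mor}, the supercuspidal support of $\pi$ is therefore a depth zero representation $\pi_0$ of a Levi subgroup of $G'$ which contains this cuspidal representation. The restriction of $\rec$ to inertia is compatible with parabolic induction; for $\GSp_4$ and $\GU_2(D)$ this is read off from the lists of parameters in \cite{GT,GTan}. It remains to find the inertial type of $\pi_0$.

If the Levi subgroup is a product of inner forms of general linear groups, the level zero Jacquet--Langlands correspondence preserves the pair $(T_w,\theta_{w,\nu})$ \cite{SZ}, which gives the result. Otherwise $\pi_0=\pi$ is one of the supercuspidal representations that the construction of \cite{DR} attaches to a parameter of type $\tau(w,\nu)$. Lust proved that this construction agrees with $\rec$ for both $\GSp_4$ and $\GU_2(D)$ \cite{Lust}.
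\end{proof}

\subsection{Genericity}\label{sub:generic}
Fix a tame representation $\rhobar=(\rhobar_v)_{v\mid p}$ with values in the dual group of $G$. We assume that its restriction to inertia is $\overline\tau(s,\mu)$, where $s\in W\varphi$ and $0<\pair{\mu,\alpha^\vee}<p$ for all positive roots $\alpha$. We say that a statement holds for \emph{sufficiently generic} $\rhobar$ if there is a nonzero integral polynomial $f$, depending only on $G$, such that it holds whenever $p\nmid f(\mu_j)$ for all $j\in\mathcal J$.

A vector is \emph{near $\mu$} if each of its components differs from that of $\mu$ by an amount bounded in terms of $G$ alone. This bound is enlarged finitely many times below, and $f$ is chosen afterwards. By multiplying translates of polynomials, we may assume that $p$ is large and that all weights near $\mu$ satisfy the genericity hypotheses of the results we quote. In particular, they are as far from the walls $\pair{\cdot,\alpha^\vee}\in p\Z$ as we need. From now on $\rhobar$ is sufficiently generic.

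\subsection{Jordan--H\"older factors}
The \emph{walls} of $X_\R$ are the hyperplanes $\pair{x,\alpha^\vee}=k$ with $k\in\Z$. For points on no wall, write $a\uparrow b$ if $b$ is obtained from $a$ by successive reflections in walls, each adding a positive multiple of a positive root. Let $a^+$ be the dominant $W$-conjugate of $a$. We use the following standard facts.
\begin{enumerate}
\item[(O1)] The order $\uparrow$ is invariant under translation by $X$ and is reversed by $w_0$.
\item[(O2)] We have $a\uparrow a^+$, and $a\uparrow a+\alpha$ for every positive root $\alpha$. Hence $(a+\zeta)^+\uparrow a^++\zeta^+$ for $\zeta\in X$.
\item[(O3)] If $a\uparrow b$ and both are dominant, then $a\in\Conv(Wb)$ and $|a|\le|b|$, with equality only if $a=b$.
\end{enumerate}
We define $\uparrow_K$ and $a^{+K}$ in the same way using $\Phi_K$.

\begin{prop}[Jantzen]\label{prop:Jantzen}
Let $\nu$ be a $W$-conjugate of a weight near $\mu$, and let $w\in W_Ku$. The constituents of $\overline{R^K_w(\nu)}$ are the $\sigma_K(\xi)$, with $\xi$ $K$-restricted, such that
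\[
p^{-1}\bigl(\nu-(p-w)v\bigr)^{+K}\ \uparrow_K\ p^{-1}\xi\qquad\text{for some }v\in X.
\]
\end{prop}

This is the generic decomposition pattern of \cite{Jan}; see also the appendix of \cite{Her} and \cite[Proposition 2.3.6]{LLHLM}. For the two maximal parahorics of $\GU_2(D)$, the derived group of the reductive quotient is $\SL_2(\F_p)$ or $\SL_2(\F_{p^2})$. There the proposition is the classical fact that the projective cover of $\sigma_K(\xi)$ has character $\sum_{w\in W_Ku}R^K_w(\xi)$.

We now restate this geometrically. Fix a $\varphi$-invariant point $c$ with $0<\pair{c,\alpha^\vee}<1$ for all positive roots, and put
\[
\cP=\{\nu+wc\mid \nu\in\mu-\eta+\Lambda,\ w\in W\varphi\},\qquad P_{\rhobar}=\mu+sc .
\]
The affine Weyl group acts freely on alcoves, so a point $P=\nu+wc$ of $\cP$ determines $\nu$ and $w$. We call $w$ its \emph{Weyl part}, and put
\[
\tau(P)=\tau(w,\nu),\qquad \JH(P)=\JH(\overline{R_w(\nu)}).
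\]
All points of $\cP$ considered below are near $\mu$.

Fix $K$. For $y\in W$, let $\Phi_y=y^{-1}\Phi_K$ and $W_y=y^{-1}W_Ky$. Let $\cP_y\subset\cP$ be the set of points whose Weyl part lies in $y^{-1}W_Kuy$. Such Weyl parts preserve $\Phi_y$. For $P=\nu+wc\in\cP_y$, put
\[
\Theta_y(P)=R^K_{ywy^{-1}}(y\nu).
\]
Its inertial type is $\tau(P)$.

We call $x\in X$ a \emph{$y$-vertex} of $P$ if $(y(P-x))^{+K}$ pairs with every simple coroot of $\Phi_K$ to a number in $(0,1)$. Write $x=\nu+wv$, so that $P-x=w(c-v)$. The points $x/p$ and $c$ lie in the same alcove for $\Phi_y$. Hence $(y(x-pv))^{+K}$ is $K$-restricted, and we can define
\[
\sigma_y(P,x)=\sigma_K\bigl((y(x-pv))^{+K}\bigr),\qquad O_y(P,x)=x+W_y(P-x)\subset\cP_y .
\]
All these objects depend only on the coset $W_Ky$. In the split case we say \emph{vertex} and write $\kappa(P,x)$.

\begin{lemma}\label{lem:JH}
Let $P\in\cP_y$.
\begin{enumerate}
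\item If $x$ is a $y$-vertex of $P$ and $Q\in O_y(P,x)$, then $\sigma_y(P,x)=\sigma_y(Q,x)$, and this weight is a constituent of $\overline{\Theta_y(Q)}$.
\item Each Weyl chamber of $\Phi_y$ contains $P-x$ for some $y$-vertex $x$. The weight $\sigma_y(P,x)$ depends only on this chamber.
\item Every constituent of $\overline{\Theta_y(P)}$ has the form $\sigma_y(Q,x)$ with $P\in\Conv O_y(Q,x)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The points of $O_y(P,x)$ are the $x+w'(c-v)$ with $w'\in W_yw$. They all give the same $x-pv$. Apply Proposition \ref{prop:Jantzen} with equality.

(2) The lattice $X$ contains fundamental weights for $\Phi_y$. So $x$ exists, and is unique modulo $y^{-1}X_K^0$. Changing it changes $y(x-pv)$ by an element of $(p-u)X^0_K$.

(3) Let $\sigma_K(\xi)$ be a constituent. By Proposition \ref{prop:Jantzen} there is $v\in X$ such that, with $x=\nu+wv$,
\[
(y(x/p-v))^{+K}\uparrow_K\xi/p .
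\]
The pairings of $v$ with the coroots of $\Phi_y$ are then bounded, so $x/p$ and $c$ lie in the same alcove for $\Phi_y$. We can write $\xi=(y(x-pv_1))^{+K}$ with $v_1\in v+\Z\Phi_y$. Replacing $x/p$ by $c$ gives $(y(c-v))^{+K}\uparrow_K(y(c-v_1))^{+K}$. By (O3), $c-v$ lies in $\Conv W_y(c-v_1)$. Take $Q=x+w(c-v_1)$.
\end{proof}

In the split case we need a converse, together with the description of Herzig's set $W^?(\rhobar)$.

\begin{prop}[{\cite[Propositions 2.3.7 and 2.6.2]{LLHLM}, \cite[\S2.5]{Lee}}]\label{prop:split}
Let $P,P'\in\cP$, and let $\omega$ be a vertex of $P$.
\begin{enumerate}
\item $\kappa(P,\omega)\in\JH(P')$ if and only if $(P'-\omega)^+\uparrow(P-\omega)^+$.
\item $\kappa(P,\omega)\in W^?(\rhobar)$ if and only if $(P_{\rhobar}-\omega)^+\uparrow\eta+w_0(P-\omega)^+$.
\end{enumerate}
Every element of $W^?(\rhobar)$ has the form $\kappa(P,\omega)$.
\end{prop}

In the notation of the references, $P=\widetilde w(\tau)(c)$, $P_{\rhobar}=\widetilde w(\rhobar)(c)$, and $\kappa(P,\omega)=F_{(\widetilde w_1,\omega)}$, where $\widetilde w_1(c)=\eta+w_0(P-\omega)^+$. The condition $\nu\in\mu-\eta+\Lambda$ says that the lowest alcove presentations are compatible.

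We call $P\in\cP$ \emph{admissible} if $\JH(P)\cap W^?(\rhobar)\neq\emptyset$. By the proposition and (O3), admissible points are near $\mu$ with a bound that is independent of all later choices.

\begin{lemma}\label{lem:move}
Suppose that $\kappa(P_1,\omega)\in\JH(P)\cap W^?(\rhobar)$. Let $\omega'$ be a vertex of $P$ such that $P-\omega'$ and $P-\omega$ lie in the same Weyl chamber. Then $\kappa(P,\omega')\in W^?(\rhobar)$ and $|P-\omega'|\le|P-\omega|$.
\end{lemma}
\begin{proof}
Put $a=(P-\omega)^+$, $b=(P_1-\omega)^+$ and $b'=(P-\omega')^+$. Then $\zeta=a-b'$ is a dominant element of $X$, and it is $W$-conjugate to $\omega'-\omega$. As $b'$ and $\zeta$ are dominant, $|b'|\le|a|$.

We have $a\uparrow b$, so $w_0b\uparrow w_0b'+w_0\zeta$ by (O1). Using (O2) and Proposition \ref{prop:split}(2),
\[
(P_{\rhobar}-\omega')^+\ \uparrow\ (P_{\rhobar}-\omega)^+-w_0\zeta\ \uparrow\ \eta+w_0b-w_0\zeta\ \uparrow\ \eta+w_0b'.\qedhere
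\]
\end{proof}

\subsection{The predicted weights}
Let $\kappa(\xi_0)\in W^?(\rhobar)$, $\xi\in W\xi_0$ and $w\in W_Ku$. By genericity there is $v\in X$, unique modulo $X_K^0$, such that $\xi-(p-w)v$ is $K$-restricted. Put $\sigma_K(w,\xi)=\sigma_K(\xi-(p-w)v)$.

\begin{defn}\label{def:W?}
Let $W^?_K(\rhobar)$ be the set of these weights $\sigma_K(w,\xi)$ with $\xi$ $K$-dominant.
\end{defn}

\begin{lemma}\label{lem:W?}
The set $W^?_K(\rhobar)$ consists of the weights $\sigma_y(P,x)$ for which $P$ has a vertex $\omega$ with the following property:
\begin{itemize}
\item[($*$)] $\kappa(P,\omega)\in W^?(\rhobar)$, and $P-x$ and $P-\omega$ lie in the same Weyl chamber of $\Phi_y$.
\end{itemize}
\end{lemma}
\begin{proof}
Assume ($*$), and write $P=\nu+wc$, $x=\nu+wv$ and $\omega=\nu+wv'$. Then $c-v$ and $c-v'$ lie in the same chamber of $\Phi_y$. After changing $y$ within $W_Ky$, both $y(c-v)$ and $y(c-v')$ are $K$-dominant. Thus $\xi=y(\omega-pv')$ is a $K$-dominant conjugate of the restricted weight defining $\kappa(P,\omega)$. The $K$-restricted weight $y(x-pv)$ is congruent to $\xi$ modulo $(p-ywy^{-1})X$. Hence $\sigma_y(P,x)=\sigma_K(ywy^{-1},\xi)$.

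Conversely, consider $\sigma_K(w_1,\xi)$ as in Definition \ref{def:W?}. By Proposition \ref{prop:split}, $\kappa(\xi_0)=\kappa(P_1,\omega)$ for some $P_1=\omega+w'(c-v')$. Changing $\xi_0$ by $(p-\varphi)X^0$ has no effect, so we may assume that $\xi=y(\omega-pv')$ for some $y\in W$. Put $P=\omega+y^{-1}w_1y(c-v')$. Then $P\in\cP_y$ and $\kappa(P,\omega)=\kappa(P_1,\omega)$. Choose $x$ by Lemma \ref{lem:JH}(2) so that ($*$) holds. The first paragraph gives $\sigma_y(P,x)=\sigma_K(w_1,\xi)$.
\end{proof}

\section{Potentially crystalline deformation rings}\label{sec:def}

\subsection{Components and cycles}
Let $R^\square$ be the completed tensor product of the framed deformation rings of the $\rhobar_v$. For $\GSp_4$ we fix the similitude character; this removes one formal variable at each place from the rings below \cite[Lemma 5.1.2]{Lee}. For dominant $\lambda\in\Lambda$ and $P\in\cP$, let $R^\lambda(P)$ be the potentially crystalline quotient of Hodge type $\lambda+\eta$ and inertial type $\tau(P)$. The nonzero rings $R^\lambda(P)$ are $\cO$-flat and equidimensional, all of the same dimension. Let $Z^\lambda(P)$ be the cycle of $\Spec R^\lambda(P)/p$. We omit $\lambda$ when it is $0$.

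\begin{thm}[Le--Le Hung--Levin--Morra, Lee]\label{thm:local}
Let $\lambda$ be bounded in terms of $G$, and let $P$ be near $\mu$.
\begin{enumerate}
\item The ring $R^\lambda(P)$ is zero or a domain.
\item There are nonempty closed subsets $\cC_\kappa\subset\Spec R^\square/p$, for $\kappa\in W^?(\rhobar)$, which are independent of $P$ and satisfy
\[
\Spec R(P)/p=\bigcup_{\kappa\in\JH(P)\cap W^?(\rhobar)}\cC_\kappa .
\]
Each $\cC_\kappa$ in this union is a union of irreducible components of the left side, and distinct $\cC_\kappa$ have no component in common.
\item There are cycles $Z_\kappa$, independent of $\lambda$ and $P=\nu+wc$, such that
\[
Z^\lambda(P)=\sum_\kappa[\overline{R_w(\nu)\otimes V(\lambda)}:\kappa]\,Z_\kappa .
\]
\end{enumerate}
\end{thm}

For $\GL_n$, see \cite[Theorems 7.3.2 and 7.4.2, Proposition 7.4.7, Corollary 8.5.2]{LLHLM}. For $\GSp_4$, see \cite[Theorems 4.4.3 and 4.5.2, Proposition 4.5.5, Theorem 6.1.3]{Lee}. Here $\cC_\kappa$ is the pullback of the component of the Emerton--Gee stack labeled by $\kappa$. Part (1) holds for several places at once because the unibranch theorem behind it allows any finite index set (\cite[Theorem 3.7.1]{LLHLM}, \cite[Theorem 3.4.1]{Lee}).

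In particular, $R(P)\neq0$ if and only if $P$ is admissible.

\begin{prop}\label{prop:indep}
Fix $w\in W\varphi$. The cycles $Z(P)$, for admissible $P$ with Weyl part $w$, are linearly independent.
\end{prop}
\begin{proof}
Let $S$ be a nonempty set of such points. We find a component that occurs in $Z(P)$ for exactly one $P\in S$.

Choose $P\in S$ and $\kappa=\kappa(P_1,\omega)\in\JH(P)\cap W^?(\rhobar)$ with $|P-\omega|$ minimal. By Lemma \ref{lem:move} we may assume that $P_1=P$. Suppose that $\kappa\in\JH(P')$ for some $P'\in S$. Then $(P'-\omega)^+\uparrow(P-\omega)^+$. By minimality and (O3), $P'-\omega=z(P-\omega)$ for some $z\in W$. The Weyl part of $P'$ is then $zw$, so $z=1$ and $P'=P$. By Theorem \ref{thm:local}(2), any component of $\cC_\kappa$ has the required property.
\end{proof}

\subsection{Non-generic types}
Forms on a non-split group can be Steinberg at $p$, so we need to exclude semistable lifts of non-generic type. We use the rank one computation familiar from weight elimination (cf.\ \cite{Enns}).

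\begin{prop}\label{prop:near}
Suppose that $\rhobar$ has a potentially semistable lift of Hodge type $\eta$ and inertial type $\tau(u,\nu_0)$, where $\nu_0\in X$ is arbitrary. Then there are $y\in W$ and $\nu+wc\in\cP$ near $\mu$ such that $ywy^{-1}=u$ and $y\nu\equiv\nu_0 \pmod{(p-u)X}$.
\end{prop}
\begin{proof}
Fix a place above $p$ and a compatible system of fundamental characters $\omega_d$. To a tame character $\omega_d^a$ we attach its \emph{exponent} $a/(p^d-1)\in\R/\Z$, which does not depend on $d$. We claim that the inertial characters of $\rhobar$ and of $\overline\tau(u,\nu_0)$ can be matched so that their exponents differ by at most $(n-1)/(p-1)$.

Take $d$ so divisible that $\rhobar$ has a stable full flag over $\Q_{p^d}$, and that the lift is semistable over $L=\Q_{p^d}((-p)^{1/e})$, where $e=p^d-1$. By \cite{Kis}, the lift has a Breuil--Kisin module of height at most $n-1$ over $L$. It carries descent data to $\Q_{p^d}$, given modulo the variable $t$ by the inertial type. The flag induces a filtration of its reduction by saturated submodules.

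A graded piece has a basis $(e_i)_{i\in\Z/d}$ of eigenvectors for the descent data. Frobenius sends $e_{i-1}$ to a unit times $t^{r_i}e_i$, with $0\le r_i\le(n-1)e$. Its $d$-th power sends $e_i$ to a unit times $t^{ea}e_i$, where
\[
a=e^{-1}\sum_{k=0}^{d-1}p^kr_{i-k}\le\frac{(n-1)e}{p-1}.
\]
This $a$ is an integer because Frobenius commutes with the descent data. The inertial character of the piece is that of $t^{-a}e_i$, while the corresponding character of the type is that of $e_i$. (With contravariant conventions both are inverted.) This proves the claim.

By the definition of $\tau(w,\nu)$, its exponents at the various embeddings are the coordinates of $(p-w)^{-1}\nu$, up to $W$ and a fixed permutation of $\mathcal J$. For $\GSp_4$ we use the coordinates of the standard representation of the dual group. Put $x_0=(p-u)^{-1}\nu_0$ and $x_1=(p-s)^{-1}\mu$. Modulo $X^0_\R$ we have $x_1=\mu/p+O(1/p)$, so the exponents of $\rhobar$ are separated by a large multiple of $1/p$.

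For $\GSp_4$, the similitude characters of $\rhobar$ and of the type differ on inertia by $\overline\epsilon^{\,3}$. The separation therefore forces the matching to respect the symplectic pairing of characters. In both cases the matching is given by an element of $W$. So there are $y\in W$ and $x\in y^{-1}x_0+X$ with $x-x_1=O(1/p)$.

Put $w=y^{-1}uy$ and $\nu=(p-w)x$. Then $\nu\in X$ and $y\nu\equiv\nu_0$. Moreover
\[
\nu-\mu=(p-w)(x-x_1)+(s-w)x_1
\]
is bounded, since $s-w$ kills $X^0_\R$. Comparing determinants or similitude characters shows that the class of $\nu-\mu+\eta$ in $X/\Lambda\simeq\Z^{\mathcal J}$ lies in the image of $p-\varphi$. It is bounded, hence zero.
\end{proof}

\section{Global setup}\label{sec:global}

\subsection{Algebraic automorphic forms}\label{sub:aut}
We work in one of the following settings.
\begin{itemize}
\item[(S)] $F^+=\Q$, $D$ is a definite quaternion algebra, and $\cG=\GU_2(D)$ is the similitude group of the definite hermitian space $D^2$. The representation $\rbar:G_\Q\to\GSp_4(\overline\F_p)$ satisfies the \emph{Taylor--Wiles conditions} if it is absolutely irreducible, odd, vast and tidy in the sense of \cite[\S7.5]{BCGP}.
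\item[(U)] $F/F^+$ is a CM extension, unramified at finite places, with $F^+\ne\Q$. The prime $p$ is unramified in $F^+$, and the places above it split in $F$. The group $\cG$ is the unitary group of a central division algebra $B$ of degree $n$ over $F$ with a positive involution of the second kind. We assume that some completion of $B$ is a division algebra, that $\cG$ is quasi-split at inert places, and that the level is hyperspecial there. The representation $\rbar:G_F\to\GL_n(\overline\F_p)$ satisfies the \emph{Taylor--Wiles conditions} if $\rbar(G_{F(\zeta_p)})$ is adequate \cite{Tho}.
\end{itemize}
Put $\cO_p=\cO_{F^+}\otimes\Z_p$, and let $G'$ be the group $\cG$ at $p$. In case (U) we fix a place of $F$ above each split place of $F^+$. For a compact open subgroup $U^p\subset\cG(\mathbf A_{F^+}^{p,\infty})$, let
\[
\cA=C^\infty\bigl(\cG(F^+)\backslash\cG(\mathbf A_{F^+}^\infty)/U^p,\ \overline\F_p\bigr).
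\]
Let $\fm$ be the maximal ideal of the unramified Hecke algebra attached to $\rbar$, normalized as in Proposition \ref{prop:galois}. We say that $\rbar$ is \emph{automorphic of level $U^p$} if $\cA_\fm\neq0$, and we put
\[
W_K(\rbar)=\{\sigma\mid\Hom_K(\sigma,\cA_\fm)\neq0\}.
\]
From now on $\rbar$ is automorphic of level $U^p$ and satisfies the Taylor--Wiles conditions, and its restriction $\rhobar$ at $p$ is as in \S\ref{sub:generic}.

Since $p>n+1$ and $p$ is unramified, $\cG(F^+)$ has no element of order $p$. Hence $\Hom_K(-,\cA_\fm)$ is exact, and mod $p$ eigensystems lift to characteristic zero.

\begin{prop}\label{prop:galois}
Let $\pi$ be an automorphic representation of $\cG$ of weight $\lambda$ and level $U^p$ whose Hecke eigenvalues reduce to $\fm$. Then $\rbar$ has a lift $r_\pi$, symplectic in case (S) and polarized in case (U), which is de Rham of Hodge type $\lambda+\eta$ at $p$. At every finite place $v$ (split in $F$, in case (U)), including those above $p$,
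\[
\mathrm{WD}(r_\pi|_{G_{F_v^+}})^{\text{\rm F-ss}}\simeq\rec(\pi_v)\otimes|\cdot|^{(n-1)/2}.
\]
\end{prop}
\begin{proof}
In case (S), $\pi$ is neither CAP nor endoscopic, since $\rbar$ is irreducible. By R\"osner--Weissauer \cite[\S11]{RW}, it lifts to a cohomological cuspidal representation of $\GSp_4$ with the same local $L$-parameters. Apply \cite[\S2.7]{BCGP} to this lift.

In case (U), $\pi$ has a base change to $B^\times$ which is the expected one at all split places (\cite{CL}; cf.\ \cite[\S3.3]{CHT}). The global Jacquet--Langlands correspondence \cite{Bad} transfers it to a discrete representation of $\GL_n$, compatibly at all places. This representation is cuspidal since $\rbar$ is irreducible. Apply \cite{Car}.

In both cases we twist the representation in the reference by $\epsilon^{n-1}$.
\end{proof}

\begin{rmk}
The results quoted from \cite{BCGP} use Arthur's classification. Its dependence on the twisted weighted fundamental lemma is addressed in \cite{HD}.
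\end{rmk}

\subsection{Patching functors}
In case (S), let $\chi$ be the Teichm\"uller lift of the central character of $\cA[\fm]$. We fix the central character $\chi$ for automorphic forms and for coefficient modules, and the similitude character $\chi\epsilon^3$ for deformations. This does not change $W_K(\rbar)$. All $\Theta_y(P)\otimes V(\lambda)$ with $\lambda\in\Lambda$ have this central character.

\begin{prop}\label{prop:patch}
For each $K$ there are variables $\mathbf z=(z_1,\dots,z_m)$ and an exact functor $M$, from continuous representations of $K$ on finitely generated $\cO$-modules to finitely generated $R^\square[[\mathbf z]]$-modules, with the following properties.
\begin{enumerate}
\item For a Serre weight $\sigma$, we have $M(\sigma)\ne0$ if and only if $\sigma\in W_K(\rbar)$.
\item If $V$ is a lattice in $\Theta_y(P)\otimes V(\lambda)$, then $M(V)$ is zero or maximal Cohen--Macaulay over $R^\lambda(P)[[\mathbf z]]$.
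\item If $\sigma$ is a constituent of $V/p$, then $M(\sigma)$ is zero or maximal Cohen--Macaulay over $R^\lambda(P)[[\mathbf z]]/p$.
\end{enumerate}
\end{prop}
\begin{proof}
We use the Taylor--Wiles--Kisin construction, as written in \cite[\S5.4]{Lee} for case (S) and in \cite[\S2]{CEG} for case (U). At the places away from $p$ where $\cG$, $U^p$ or $\rbar$ ramifies, we take the reduced $\cO$-flat quotient of the unrestricted framed deformation ring. The construction has three inputs:
\begin{itemize}
\item the existence of Taylor--Wiles primes, which concerns only $\rbar$;
\item the absence of $p$-torsion in $\cG(F^+)$, which gives exactness, and freeness over the diamond operators;
\item Galois representations with local-global compatibility at the Taylor--Wiles primes, where $\cG$ is split, which come from Proposition \ref{prop:galois}.
\end{itemize}
The group at $p$ enters only through the action of $K$ on the coefficients, so the construction applies to $\cG$.

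It gives a power series ring $S_\infty$ over $\cO$, an $\cO$-flat complete local ring $R^p$, a map $S_\infty\to R^\square\widehat\otimes R^p$, and an exact functor $M$ to finitely generated $R^\square\widehat\otimes R^p$-modules. The quotient of $M(V)$ by the augmentation ideal of $S_\infty$ is dual to the space of automorphic forms with coefficients in $V^\vee$, localized at $\fm$. This gives (1). The module $M(V)$ is finite free over $S_\infty$ if $V$ is $\cO$-free, and over $S_\infty/p$ if $pV=0$.

Let $V$ be as in (2). By Propositions \ref{prop:ILLC} and \ref{prop:galois}, the Galois representations contributing to $M(V)$ have Hodge type $\lambda+\eta$ and inertial type $\tau(P)$. This type is regular, so they are potentially crystalline. Hence the action on $M(V)$ factors through $R^\lambda(P)\widehat\otimes R^p$. By the dimension formulas of \cite[Theorem A]{BG} and the usual count of variables, this ring is zero or has the same dimension as $S_\infty$. Freeness over $S_\infty$ now gives (2) and (3) over this ring.

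Finally, choose a finite injection $\cO[[\mathbf z]]\to R^p$ and restrict scalars. This preserves dimension and depth.
\end{proof}

We identify the components of $\Spec R^\lambda(P)[[\mathbf z]]/p$ with those of $\Spec R^\lambda(P)/p$. We write $M_y(P)$ for the value of $M$ on a lattice in $\Theta_y(P)$. It is nonzero if and only if $\overline{\Theta_y(P)}$ has a constituent in $W_K(\rbar)$.

\section{Applications}\label{sec:app}

\subsection{Weight elimination}

\begin{lemma}\label{lem:start}
Let $\theta\in W_I(\rbar)$. Then $\theta$ is the reduction of $\theta_{u,y\nu}$, for some $y\in W$ and some admissible point $\nu+y^{-1}uyc$.
\end{lemma}
\begin{proof}
Write $\theta=\overline\theta_{u,\nu_0}$. There is an automorphic representation $\pi$ of weight $0$, with eigenvalues reducing to $\fm$, such that $\pi_p|_I$ contains $\theta_{u,\nu_0}$. By Propositions \ref{prop:ILLC} and \ref{prop:galois}, $\rhobar$ has a potentially semistable lift of Hodge type $\eta$ and type $\tau(u,\nu_0)$. Proposition \ref{prop:near} gives $y$ and a point $P$ near $\mu$. The type is then regular, so $R(P)\neq0$ and $P$ is admissible.
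\end{proof}

\begin{thm}\label{thm:elim}
We have $W_K(\rbar)\subset W^?_K(\rhobar)$.
\end{thm}
\begin{proof}
Let $\sigma\in W_K(\rbar)$. It contains a character $\theta$ of $I$. Then $\theta\in W_I(\rbar)$, and $\sigma$ is a quotient of $\Ind_I^K\theta$. By Lemmas \ref{lem:start} and \ref{lem:JH}(3), $\sigma=\sigma_y(Q,x)$ for some $y$, $Q$ and $x$.

Let $\cC$ be an irreducible component of the support of $M(\sigma)$. By Lemma \ref{lem:JH}(1) and Proposition \ref{prop:patch}(3), it is a component of $\Spec R(P)/p$ for every $P\in O_y(Q,x)$. By Theorem \ref{thm:local}(2), there is a single weight $\kappa(P_1,\omega)\in W^?(\rhobar)$ which lies in $\JH(P)$ for all these $P$.

Choose $P\in O_y(Q,x)$ so that $x-\omega$ lies in the closure of the chamber of $\Phi_y$ containing $P-x$. Then $P-\omega=(P-x)+(x-\omega)$ lies in this chamber. Lemma \ref{lem:move} gives a vertex $\omega'$ of $P$ satisfying ($*$). Since $\sigma=\sigma_y(P,x)$, Lemma \ref{lem:W?} completes the proof.
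\end{proof}

\subsection{The weight part of Serre's conjecture}

\begin{prop}\label{prop:isolate}
Suppose that $y$, $P$, $x$ and $\omega$ satisfy ($*$), and that $M_y(P)\neq0$. Then $\sigma_y(P,x)\in W_K(\rbar)$.
\end{prop}
\begin{proof}
Put $\kappa=\kappa(P,\omega)$, and let $\cC$ be a component of $\cC_\kappa$. Since $R(P)$ is a domain, $M_y(P)$ has full support. By exactness, $\cC$ lies in the support of $M(\sigma)$ for some constituent $\sigma$ of $\overline{\Theta_y(P)}$. It suffices to show that $\sigma=\sigma_y(P,x)$.

By Lemma \ref{lem:JH}(3), $\sigma=\sigma_y(Q,x')$ with $P\in\Conv O_y(Q,x')$. For each $Q'\in O_y(Q,x')$ we have $\cC\subset\Spec R(Q')/p$, so $\kappa\in\JH(Q')$. Proposition \ref{prop:split}(1) and (O3) give
\[
|Q'-\omega|\le|P-\omega|\qquad\text{for all }Q'\in O_y(Q,x').
\]
The differences of these points lie in $\Lambda_\R$, where $|\cdot|^2$ is strictly convex. Hence $P\in O_y(Q,x')$, and $\sigma=\sigma_y(P,x')$.

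Let $\alpha\in\Phi_y$ and $t=\pair{P-x',\alpha^\vee}$. The point $P-t\alpha$ belongs to $O_y(P,x')$, so
\[
0\ \ge\ |P-t\alpha-\omega|^2-|P-\omega|^2\ =\ -t\,\pair{x'-\omega,\alpha^\vee}\,|\alpha|^2 .
\]
Therefore $\pair{P-\omega,\alpha^\vee}=t+\pair{x'-\omega,\alpha^\vee}$ has the sign of $t$. Thus $P-x'$ lies in the same chamber of $\Phi_y$ as $P-\omega$, and hence as $P-x$. Conclude by Lemma \ref{lem:JH}(2).
\end{proof}

It remains to prove that $M_y(P)\ne0$ for all admissible $P$.

\begin{prop}\label{prop:rank}
Fix $K$, $y\in W$ and $w\in y^{-1}W_Kuy$. The rank of $M_y(P)$ over $R(P)[[\mathbf z]]$ is the same for all admissible $P$ with Weyl part $w$.
\end{prop}
\begin{proof}
Put $P_0=\mu-\eta+wc$. Choose a dominant $\lambda\in\Lambda$, bounded in terms of $G$, such that $P-P_0$ is a weight of $V(\lambda)$ for every admissible $P$ with Weyl part $w$. Let $m_\zeta$ be the weight multiplicities of $V(\lambda)$. Theorem \ref{thm:local}(3) and Lemma \ref{lem:tensor} for the split group give
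\[
Z^\lambda(P_0)=\sum_\zeta m_\zeta\,Z(P_0+\zeta).
\]

If $N$ is a torsion-free module of rank $r$ over one of our domains $A$, then the cycle of $N/p$ is $r$ times that of $A/p$. Let $V$ be a lattice in $\Theta_y(P_0)\otimes V(\lambda)$. Let $r$ and $r_\zeta$ be the ranks of $M(V)$ and $M_y(P_0+\zeta)$, taken to be $0$ when the ring is zero. We compute the cycle of $M(V)/p$ in two ways, the second using exactness and Lemma \ref{lem:tensor} for $K$:
\[
r\sum_\zeta m_\zeta\,Z(P_0+\zeta)=\sum_\zeta m_\zeta r_\zeta\,Z(P_0+\zeta).
\]
By Proposition \ref{prop:indep}, $r_\zeta=r$ whenever $P_0+\zeta$ is admissible.
\end{proof}

\begin{thm}\label{thm:types}
Suppose that $G'$ is isotropic. For every $K$, every $y\in W$ and every admissible $P\in\cP_y$, we have $M_y(P)\neq0$.
\end{thm}
\begin{proof}
Call $(K,y,w)$ \emph{automorphic} if $M_y(P)\ne0$ for some admissible $P$ with Weyl part $w$. By Proposition \ref{prop:rank}, this then holds for all such $P$.

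\emph{Step 1.} We show that this property does not depend on $w$. Choose $z\in W$ with $zw_0c=sc$, and put $\nu=\mu-z\eta$. Then $\nu\in\mu-\eta+\Lambda$ and $(P_{\rhobar}-\nu)^+=\eta+w_0c$. For $w\in y^{-1}W_Kuy$, put $P_w=\nu+wc$. Then $\nu$ is both a vertex and a $y$-vertex of $P_w$, and $\kappa(P_w,\nu)\in W^?(\rhobar)$ by Proposition \ref{prop:split}(2). So $P_w$ is admissible, and ($*$) holds with $x=\omega=\nu$.

If $(K,y,w)$ is automorphic, then $\sigma_y(P_w,\nu)\in W_K(\rbar)$ by Proposition \ref{prop:isolate}. By Lemma \ref{lem:JH}(1), this weight is a constituent of $\overline{\Theta_y(P_{w'})}$ for every $w'$. Hence every $(K,y,w')$ is automorphic.

\emph{Step 2.} Let $Y$ be the set of $y\in W$ such that $(I,y,y^{-1}uy)$ is automorphic. It is nonempty by Lemma \ref{lem:start}. For any $K\supset I$, we have
\[
\Theta_y(\nu+y^{-1}uyc)=\Ind_I^K\theta_{u,y\nu}.
\]
By Frobenius reciprocity, $y\in Y$ if and only if $(K,y,y^{-1}uy)$ is automorphic. By Step 1, this means that $(K,y,w)$ is automorphic for all $w$, a condition which depends only on $W_Ky$. Thus $Y$ is stable under left multiplication by every $W_K$. By Lemma \ref{lem:generate}, $Y=W$. Hence every triple $(K,y,w)$ is automorphic.
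\end{proof}

\begin{thm}\label{thm:main}
Let $\cG$ be as in \S\ref{sub:aut}, with $G'$ isotropic. Suppose that $\rbar$ is automorphic of level $U^p$, satisfies the Taylor--Wiles conditions, and is tame and sufficiently generic at $p$. Then $W_K(\rbar)=W_K^?(\rhobar)$ for every parahoric subgroup $K$.
\end{thm}
\begin{proof}
One inclusion is Theorem \ref{thm:elim}. By Lemma \ref{lem:W?}, an element of $W^?_K(\rhobar)$ has the form $\sigma_y(P,x)$, where ($*$) holds for some vertex $\omega$. Then $P$ is admissible, so $M_y(P)\ne0$ by Theorem \ref{thm:types}. Apply Proposition \ref{prop:isolate}.
\end{proof}

\begin{rmk}\label{rmk:anisotropic}
The group $G'$ is always isotropic in case (S), and is isotropic in case (U) exactly when all $m_v\ge2$. Isotropy was used only to show that $Y=W$. Theorem \ref{thm:elim} and Propositions \ref{prop:isolate} and \ref{prop:rank} hold without it.
\end{rmk}

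\subsection{Superspecial Siegel modular forms}\label{sub:GU2}
We make the answer explicit in case (S), with $D$ ramified at $p$. Identify $X/X^0$ with $\Z^2$, on which $W$ acts by signed permutations. Then $u(a,b)=(-b,-a)$. There are two maximal parahorics containing $I$.
\begin{itemize}
\item The superspecial one, $K_1=\GU_2(\cO_{D_p})$, has roots $\pm(1,-1)$. Its reductive quotient is the group of unitary similitudes of $\F_{p^2}^2$.
\item The other one, $K_2$, has the four long roots. Its reductive quotient is $\{g\in\GL_2(\F_{p^2})\mid\det g\in\F_p^\times\}$.
\end{itemize}

The four restricted alcoves form a chain $C_0\uparrow C_1\uparrow C_2\uparrow C_3$, and no other dominant alcove lies below them. The vertices of $\nu+wc$ are the points $\nu+wz$, where $z$ is one of the following eight vectors. We write $h(z)=i$ when $(c-z)^+\in C_i$.
\[
\begin{array}{c|cccc}
h(z)&0&1&2&3\\\hline
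z\text{ even}&(0,0)&(1,1)&(1,-1)&(-1,1)\\
z\text{ odd}&(1,0)&(0,1)&(0,-1)&(2,1)
\end{array}
\]
Here the parity of $(a,b)$ is that of $a+b$.

Given $y$ and $z$, choose $v$ such that, for each $\alpha\in\Phi_y$ which is positive in $\Phi$,
\[
\pair{v,\alpha^\vee}=0\ \text{ if }\pair{z,\alpha^\vee}\le0,\qquad \pair{v,\alpha^\vee}=1\ \text{ otherwise}.
\]
By Theorem \ref{thm:main}, Lemma \ref{lem:W?} and Proposition \ref{prop:split}(2), the modular weights are the
\[
\sigma_y(\nu+wc,\ \nu+wv),\qquad \nu\equiv\mu+sz'-wz \pmod{X^0},\qquad \nu\in\mu-\eta+\Lambda .
\]
Here $y\in W_K\backslash W$, $w\in y^{-1}W_Kuy$, and $z,z'$ have opposite parity with $h(z)+h(z')\le3$. By genericity, two of these weights agree only if they have the same coset $W_Ky$ and the same orbit $O_y$. Listing the orbits gives the following numbers.
\[
\begin{array}{c|cccccc}
s(a,b)&(a,b)&(a,-b)&(-a,b)&(-a,-b)&\pm(b,a)&\pm(-b,a)\\\hline
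\#W_{K_1}(\rbar)&44&44&48&64&54&46\\
\#W_{K_2}(\rbar)&32&32&32&32&36&36
\end{array}
\]
The first column is the case where $\rhobar$ is a sum of characters, and the last is the case where it is irreducible.

\end{document}
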